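\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{teo}{Theorem}[section]
\newtheorem{fact}[teo]{Fact}
\newtheorem{Lemma}[teo]{Lemma}
\newtheorem{Cor}[teo]{Corollary}
\newtheorem{Question}[teo]{Question}
\newtheorem{problem}[teo]{Problem}
\newtheorem{claim}{Claim}[teo]
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\newtheorem{Notation}[teo]{Notation}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\er}{\mathbb{R}}
\newcommand{\en}{\mathbb{N}}
\newcommand{\zet}{\mathbb{Z}}
\newcommand{\ce}{\mathbb{C}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bt}{\mathbf{t}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\tr}{tr}

\title{Automorphisms and saturation of corona algebras}
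\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Coskey and Farah conjectured that under the Continuum Hypothesis the corona of every separable non-unital C*-algebra has nontrivial automorphisms. We prove this for every corona that is not a finite direct sum of homogeneous C*-algebras. These are exactly the coronas for which the Continuum Hypothesis yields outer automorphisms that are inner on each separable subalgebra. Any other corona has center $C(\beta X\setminus X)$ for some locally compact Polish space $X$, and it has $2^{\cc}$ automorphisms if and only if its center does. In particular the conjecture holds for all antiliminal algebras and for all algebras with an approximate unit of projections. We also prove that the corona of a simple non-unital $\sigma$-unital C*-algebra is never countably quantifier-free saturated, and neither is the quotient of $N\,\overline\otimes\,\mc B(\ell^2)$ by its Breuer ideal for a II$_1$ factor $N$. This answers questions of Farah--Vignati and of Eagle--Vignati.
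\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the corona $Q(A)=M(A)/A$ of a non-unital C*-algebra $A$, and two questions about it: how many automorphisms it has, and how saturated it is. The questions are linked by the Continuum Hypothesis (CH), under which an infinite dimensional countably saturated C*-algebra of cardinality $\cc=2^{\aleph_0}$ has $2^{\cc}$ automorphisms \cite[Theorem 3.1]{FS}. Coronas of $\sigma$-unital algebras always have a weaker property, countable degree-$1$ saturation \cite{FH,EV}. Eagle and Vignati suggested that less than full saturation ought to suffice for constructing automorphisms \cite[\S 1]{EV}.

For coronas this expectation is a conjecture of Coskey and Farah \cite[Conjecture 1.2]{CF}: under CH, the corona of every separable non-unital C*-algebra has nontrivial automorphisms. Here an automorphism is \emph{trivial} if its graph lifts to a strictly Borel subset of $M(A)^2$. There are at most $\cc$ of these, so the conjecture is often stated in the stronger form that $Q(A)$ has $2^{\cc}$ automorphisms. The opposite conjecture, that forcing axioms leave only trivial automorphisms, was proved by Vignati \cite{V2}.

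The conjecture has been confirmed one class at a time. Rudin \cite{Ru} treated $c_0$, and Phillips and Weaver \cite{PW} the compact operators. Coskey and Farah \cite[Theorem 1.4]{CF} treated algebras with a non-unital primitive quotient, which include the simple and the stable ones. Direct sums of unital algebras, and some algebras of one-dimensional spaces, were handled by Farah and Shelah \cite{FS}. A further class appears in \cite[Corollary 2.14]{FH}, and Vignati \cite{V1} treated manifolds. See \cite{FGVV} for a survey. As noted in \cite[\S 1]{CF}, the methods there do not cover even all algebras with an approximate unit of projections.

Our main result needs no structural assumption on $A$. Call a unital C*-algebra \emph{Azumaya} if it is a finite direct sum of homogeneous C*-algebras, that is, the section algebra of a bundle of matrix algebras over a compact space. Call an automorphism \emph{locally inner} if on each separable subalgebra it agrees with an inner automorphism. The following is proved in Sections \ref{sec:comm} and \ref{sec:CH}.

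\begin{teo}\label{thmA}
Assume the Continuum Hypothesis. Let $A$ be a $\sigma$-unital, non-unital C*-algebra of cardinality $\cc$. Then the following are equivalent:
\begin{enumerate}[(1)]
\item $Q(A)$ is not Azumaya,
\item $Q(A)$ has $2^{\cc}$ locally inner automorphisms,
\item $Q(A)$ has a locally inner automorphism that is not inner.
\end{enumerate}
\end{teo}

In Section \ref{sec:Azumaya} we show that the Azumaya case is commutative in all essentials. We write $X^*=\beta X\setminus X$.

\begin{teo}\label{thmB}
Let $A$ be separable and non-unital, and suppose that $Q(A)$ is Azumaya. Then $Q(A)\cong Q(B)$, where $B$ is a quotient of a hereditary subalgebra of $A$ and is a finite direct sum of homogeneous algebras. If $X$ is the spectrum of $B$, then the center of $Q(A)$ is $C(X^*)$, and
\[\cc\cdot|\Aut(Q(A))|=\cc\cdot|\Homeo(X^*)|.\]
\end{teo}

Thus, for a given $A$, the strong form of the conjecture is either true by Theorem \ref{thmA} or equivalent to the same assertion about a single space $X$. We do not decide that assertion for general $X$. Known facts about it already give the following.

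\begin{Cor}\label{corC}
Assume the Continuum Hypothesis, and let $A$ be separable and non-unital. Then $Q(A)$ has $2^{\cc}$ automorphisms, and hence nontrivial ones, in each of the following cases:
\begin{enumerate}[(1)]
\item $A$ has an approximate unit of projections,
\item there is no positive contraction $e\in A$ such that $\overline{(1-e)A(1-e)}$ is subhomogeneous.
\end{enumerate}
\end{Cor}

The first case contains all AF algebras and all algebras of real rank zero. The second contains all antiliminal algebras, in particular all $\mc Z$-stable ones. It also contains $C_0(X,D)$ for every noncompact $X$ and every $D$ that is not subhomogeneous.

Our last result shows that Theorem \ref{thmA} could not have been obtained from saturation. The Calkin algebra is known not to be countably quantifier-free saturated, for $K$-theoretic reasons \cite[\S 4]{FH}, \cite{FHi}. Farah and Vignati asked whether some simple separable algebra has a countably saturated corona \cite[Question 6.2]{FV}. Eagle and Vignati asked whether the quotient in (2) below is quantifier-free saturated, and whether the answer depends on the factor \cite[Question 6.1]{EV}. Both questions are answered in Section \ref{sec:sat} by one type, which makes no use of $K$-theory.

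\begin{teo}\label{thmD}
The following algebras are not countably quantifier-free saturated:
\begin{enumerate}[(1)]
\item $Q(A)$, where $A$ is $\sigma$-unital and has a non-unital primitive quotient; in particular $A$ may be any non-unital $\sigma$-unital algebra that is simple or stable;
\item $(N\,\overline\otimes\,\mc B(\ell^2))/\mc K$, where $N$ is a von Neumann algebra with a faithful normal tracial state and $\mc K$ is the closed ideal generated by the projections of finite trace.
\end{enumerate}
\end{teo}

We close the introduction by indicating the sources of our methods. Automorphisms are obtained from a binary tree of unitaries, as in \cite{PW,Fa,FH}. One supply of unitaries, the slowly oscillating functions of an approximate unit, comes from \cite{Fa,CF}. The new point is that when this supply fails, the failure itself covers the corona by four pieces resembling reduced products, and there a second supply is available. The pieces are found by an averaging argument in the spirit of Johnson and Parrott \cite{JP}. That both supplies fail only for Azumaya coronas is Theorem \ref{thm:comm}, a relative of the work of Akemann and Pedersen \cite{AP} on central sequences. The type in Theorem \ref{thmD} is modelled on the types built from disjoint rays in \cite{FS,FV}, with property (T) taking the place of connectedness. The use of finite dimensional representations of Kazhdan groups in coronas goes back to Wassermann \cite{Was}; see also \cite{MT,FaT}.

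\section{Background on coronas}\label{sec:back}

We use \cite{Bla,Ped} for standard facts on C*-algebras. The center of $C$ is $Z(C)$, and $\pi\colon M(A)\to Q(A)$ is the quotient map. No set-theoretic hypothesis is used unless it is stated.

\begin{defin}
A \emph{quantifier-free type} over a unital C*-algebra $C$ is a set of conditions $\norm{P(\overline x)}\in K$, where $P$ is a $^*$-polynomial with coefficients in $C$ and $K\subseteq\er$ is compact. The algebra $C$ is \emph{countably quantifier-free saturated} if a countable type is realized in $C_{\leq1}$ whenever its finite subsets are realized in $C_{\leq1}$ up to arbitrarily small error.
\end{defin}

Countable saturation, which allows formulas with quantifiers, is a stronger property.

An algebra is \emph{$n$-homogeneous} if all its irreducible representations have dimension $n$, and \emph{$n$-subhomogeneous} if they all have dimension at most $n$. By Fell's theorem \cite{Fell}, an $n$-homogeneous algebra has locally compact Hausdorff spectrum, and it is the algebra of sections vanishing at infinity of a locally trivial $M_n$-bundle over that space. In particular an Azumaya algebra is a finitely generated projective module over its center. We will recognize such algebras by the next lemma.

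\begin{Lemma}\label{lem:split}
Let $B$ be subhomogeneous. Suppose that, for each $n$, every nonzero pointwise limit of irreducible representations $B\to M_n$ is irreducible. Then $B$ is a finite direct sum of homogeneous algebras.
\end{Lemma}
\begin{proof}
Let $R_n$ be the space of irreducible representations $B\to M_n$, and let $I_n$ be the intersection of their kernels. By hypothesis $R_n\cup\{0\}$ is compact, so $B/I_n\subseteq C_0(R_n,M_n)$. An irreducible representation of this subalgebra is contained in the restriction of a point evaluation, and such a restriction is irreducible. Hence the $n$-dimensional representations form a closed subset of the spectrum of $B$. Finitely many of these sets partition the spectrum, so each is clopen.
\end{proof}

\begin{Notation}\label{not:h}
From now on $A$ is $\sigma$-unital and non-unital, and $M(A)\subseteq A^{**}$ acts on the space $H$ of the universal representation of $A$. Fix a strictly positive contraction in $A$, and let $h$ be its inverse, an unbounded positive operator. For $g\in C_b([0,\infty))$ we write $g$ also for $g(h)\in M(A)$. This lies in $A$ when $g$ vanishes at infinity. For an interval $J$ let $p_J$ be the corresponding spectral projection of $h$, and let $p_{\geq t}=p_{[t,\infty)}$. For open $J$ let $A_J=A\cap p_JA^{**}p_J$, the hereditary subalgebra generated by $C_0(J)$.
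\end{Notation}

\begin{fact}\label{fact:basic}
\
\begin{enumerate}[(a)]
\item\label{f:norm} For $x\in M(A)$ we have
$\norm{\pi(x)}=\lim_t\norm{p_{\geq t}x}=\lim_t\norm{p_{\geq t}xp_{\geq t}}$.
\item\label{f:sum} Let $(J_n)$ and $(J_n')$ each be a sequence of pairwise disjoint bounded intervals tending to infinity, and let $x_n=p_{J'_n}x_np_{J_n}$ be a bounded sequence in $A$. Then $\sum_nx_n$ converges strictly, and $\norm{\pi(\sum_nx_n)}=\limsup_n\norm{x_n}$.
\item\label{f:qc} Given a finite $F\subseteq M(A)$ and $t,\epsilon>0$, there is a compactly supported continuous $e\colon[0,\infty)\to[0,1]$, equal to $1$ on $[0,t]$, with $\norm{[e,b]}\leq\epsilon$ for all $b\in F$.
\item\label{f:oz} Let $\sigma$ be an irreducible representation of $A$, and let $J$ be an open interval such that $\sigma(p_J)$ has rank at least $d$. Then there are a contractive order zero map $\phi\colon M_d\to A_J$ and a unit vector $\xi$ with $\sigma(\phi(e_{11}))\xi=\xi$.
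\end{enumerate}
\end{fact}

Here \ref{f:norm} and \ref{f:sum} hold because the compactly supported functions of $h$ contain an approximate unit for $A$. Item \ref{f:qc} is the existence of quasicentral approximate units in the convex hull of a given one \cite{Arv}. For \ref{f:oz}, the algebra $A_J$ acts irreducibly on the range of $\sigma(p_J)$. By Kadison's transitivity theorem, a subalgebra of $A_J$ leaves a $d$-dimensional subspace invariant and acts on it as $M_d$. Now use that the cone over $M_d$ is projective \cite{Lor}.

\begin{Notation}
A \emph{partition} is a sequence $\bt=(t_n)$ with $0=t_0<t_1<\cdots$ and $t_n\to\infty$. Its intervals are the sets $[t_n,t_{n+1}]$. We let $S_{\bt}$ be the vector space of continuous functions $g\colon[0,\infty)\to\er$, not necessarily bounded, whose oscillation on $[t_n,t_{n+1}]$ tends to $0$.
\end{Notation}

The following is a version of the stratification used in \cite{Fa,CF}.

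\begin{Lemma}\label{lem:strat}
Let $B\subseteq M(A)$ be countable, and let $\mathbf s^0,\mathbf s^1,\ldots$ be partitions. There is a partition $\bt$ such that $S_{\bt}\subseteq\bigcap_jS_{\mathbf s^j}$, and such that $[k,b]\in A$ whenever $b\in B$ and $k\in C_b([0,\infty))$ has real and imaginary parts in $S_{\bt}$.
\end{Lemma}
\begin{proof}
Enumerate $B\cup B^*$ as $(b_j)$. Choose $t_{n+1}>t_n+1$ so large that, for all $j\leq n$, the interval $(t_n,t_{n+1})$ contains a point of $\mathbf s^j$ and
\[\norm{p_{\geq t_{n+1}}b_jp_{[0,t_n)}}\leq2^{-n}.\]
All but finitely many intervals of $\mathbf s^j$ are covered by two consecutive intervals of $\bt$, which gives the first assertion.

Let $p_n=p_{[t_n,t_{n+1})}$. For $b\in B$ write $b=b'+b''$, where $b'=\sum_{|m-n|\leq1}p_mbp_n$. Then $b''$ is the sum of a norm convergent series with terms $p_{\geq t_{n+2}}bp_n$ and $p_nbp_{\geq t_{n+2}}$, so $\norm{p_{\geq t}b''p_{\geq t}}\to0$. For $|m-n|\leq1$ the norm of $[k,p_mbp_n]$ is at most $2\norm b$ times the oscillation of $k$ on $[t_{n-1},t_{n+2}]$. Since $b'$ has only three diagonals, $\norm{p_{\geq t}[k,b']p_{\geq t}}\to0$. Apply Fact \ref{fact:basic}\ref{f:norm}.
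\end{proof}

\section{Relative commutants in coronas}\label{sec:comm}

The aim of this section is to determine when a countable set can have only the center as its relative commutant. We write $Q=Q(A)$.

\begin{teo}\label{thm:comm}
The following are equivalent:
\begin{enumerate}[(1)]
\item $Q$ is Azumaya,
\item $Q$ is finitely generated as a module over $Z(Q)$,
\item there is a countable $B\subseteq Q$ with $B'\cap Q=Z(Q)$.
\end{enumerate}
\end{teo}
\begin{proof}
Only (3)$\Rightarrow$(1) needs proof. We may assume that $B=\{\pi(b_j):j\geq1\}$, where each $b_j$ is a self-adjoint contraction. The first step turns (3) into a uniform estimate.

\begin{claim}
There is $n$ such that, for all contractions $x,y\in Q$,
\[\max_{j\leq n}\norm{[x,\pi(b_j)]}\leq1/n\quad\Longrightarrow\quad\norm{[x,y]}\leq1/2.\]
\end{claim}
\begin{proof}
Suppose not, and let the contractions $x_n,y_n\in M(A)$ lift a counterexample for $n$. We choose continuous functions $g_n$ with values in $[0,1]$, supported in disjoint bounded intervals tending to infinity, such that
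\begin{itemize}
\item $\norm{[g_n,z]}\leq2^{-n}$ for $z\in\{x_n,y_n,b_1,\ldots,b_n\}$,
\item $\norm{g_n[x_n,b_j]g_n}\leq2/n$ for $j\leq n$,
\item $\norm{g_n^2[x_n,y_n]g_n^2}\geq1/2$.
\end{itemize}
For this take $g_n=e-e'$, with $e'$ and $e$ given by Fact \ref{fact:basic}\ref{f:qc}. If $e'=1$ on a long enough initial interval, the second condition follows from Fact \ref{fact:basic}\ref{f:norm}. If $e=1$ on an initial interval reaching far enough beyond the support of $e'$, the third follows as well.

Put $x=\sum g_nx_ng_n$ and $y=\sum g_ny_ng_n$. The element $[x,b_j]$ differs from $\sum g_n[x_n,b_j]g_n$ by a norm convergent series in $A$, so $\pi(x)\in B'\cap Q$. In the same way $[x,y]$ differs from $\sum g_n^2[x_n,y_n]g_n^2$ by an element of $A$. Hence $\pi(x)$ is not central, a contradiction.
\end{proof}

Fix such an $n$, and from now on write $b_j$ for $\pi(b_j)$.

\begin{claim}\label{cl:gap}
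Let $\sigma\colon Q\to\mc B(K)$ be irreducible, and let $T\in\mc B(K)$ be a contraction with $\norm{[T,\sigma(b_j)]}\leq1/n$ for $j\leq n$. Then $\norm{[T,Y]}\leq1/2$ for every contraction $Y\in\mc B(K)$.
\end{claim}
\begin{proof}
Regard $\mc B(K)$ as a direct summand of $Q^{**}$. Consider the closed subspace
\[W=\{(x,n[x,b_1],\ldots,n[x,b_n]):x\in Q\}\]
of $Q^{n+1}$, with the maximum norm. The tuple $(T,n[T,b_1],\ldots,n[T,b_n])$ has norm at most $1$ and lies in the weak$^*$ closure of $W$, which is $W^{**}$. By Goldstine's theorem it is a weak$^*$ limit of elements of the unit ball of $W$. The previous claim now gives $\norm{[T,\sigma(y)]}\leq1/2$ for all contractions $y\in Q$. Kaplansky's density theorem completes the proof.
\end{proof}

We deduce that $Q$ is subhomogeneous. Let $\sigma$ be irreducible on $K$, and fix a unit vector $\xi\in K$. Let $P_i$ be the projection onto the span of the vectors $w\xi$, where $w$ is a word of length at most $i$ in $\sigma(b_1),\ldots,\sigma(b_n)$. Put $P_{-1}=0$. For $b=\sigma(b_j)$ we have
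\[(1-P_i)bP_i=(P_{i+1}-P_i)b(P_i-P_{i-1}).\]
These operators have orthogonal initial spaces and orthogonal ranges. So $T=\frac1{2n}\sum_{i<2n}P_i$ satisfies $\norm{[T,b]}\leq1/n$. If $\dim K>(n+1)^{2n}$, there is a unit vector $\eta$ with $T\eta=0$. Since $T\xi=\xi$, the rank one operator sending $\eta$ to $\xi$ contradicts Claim \ref{cl:gap}.

Finally, suppose that irreducible representations $\sigma_\lambda\colon Q\to M_d$ converge pointwise to a reducible one. A nontrivial projection $T$ commuting with the limit satisfies the hypothesis of Claim \ref{cl:gap} for some $\sigma_\lambda$. It fails the conclusion, since $\norm{[T,Y]}=1$ for some contraction $Y$. By Lemma \ref{lem:split}, $Q$ is Azumaya.
\end{proof}

\section{Automorphisms under the Continuum Hypothesis}\label{sec:CH}

We first isolate what the usual tree construction requires. Condition (iii) is the substitute for saturation.

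\begin{Lemma}\label{lem:tree}
Assume the Continuum Hypothesis. Let $C$ be a unital C*-algebra of cardinality $\cc$, let $G$ be a group, and let $u$ be a homomorphism from $G$ into the unitary group of $C$. Let $\mc L$ be a family of subgroups of $G$ such that:
\begin{enumerate}[(i)]
\item for all countable $\mc L_0\subseteq\mc L$ and $B\subseteq C$, some $L\in\mc L$ is contained in every member of $\mc L_0$ and satisfies $u[L]\subseteq B'$;
\item $u[L]\not\subseteq Z(C)$ for every $L\in\mc L$;
\item every decreasing sequence of cosets $g_nL_n$, with $L_n\in\mc L$, has nonempty intersection.
\end{enumerate}
Then $C$ has $2^{\cc}$ locally inner automorphisms.
\end{Lemma}
\begin{proof}
Enumerate $C$ as $(y_\alpha)_{\alpha<\omega_1}$. For $s\in2^{<\omega_1}$ we choose $g_s\in G$ and $L_s\in\mc L$ so that the cosets $g_sL_s$ decrease along each branch. The choice at the root is arbitrary. At a limit node, (iii) provides $g_s$ and (i) provides $L_s$.

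Suppose $s$ has length $\alpha$. By (ii) there are $k\in L_s$ and $z_s\in C$ with $[u(k),z_s]\neq0$. Put $g_{s0}=g_s$ and $g_{s1}=g_sk$. By (i), choose $L_{s0}=L_{s1}\subseteq L_s$ whose image under $u$ commutes with $z_s$, with $y_\alpha$, and with $u(g_{si})^*y_\alpha u(g_{si})$ for $i=0,1$.

Let $\beta\in2^{\omega_1}$. The element $\Ad u(g_{\beta\restriction\gamma})(y_\alpha)$ does not depend on $\gamma>\alpha$; call it $\Phi_\beta(y_\alpha)$. On each countable set $\Phi_\beta$ agrees with an inner automorphism, so it is an injective $^*$-homomorphism. It is onto, because for $s=\beta\restriction(\alpha+1)$ it sends $u(g_s)^*y_\alpha u(g_s)$ to $y_\alpha$. Two branches that split at $s$ give automorphisms that differ at $z_s$.
\end{proof}

\subsection*{Proof of Theorem \ref{thmA}}
The algebra $Q=Q(A)$ has cardinality $\cc$, so (2) implies (3). A locally inner automorphism fixes the center pointwise. If $Q$ is Azumaya, such an automorphism also agrees with some $\Ad u$ on a finite set generating $Q$ over $Z(Q)$, and is therefore inner. So (3) implies (1).

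Assume now that $Q$ is not Azumaya. We verify the hypotheses of Lemma \ref{lem:tree} in two cases.

\subsection*{First case} \emph{For every partition $\bt$ there is $g\in S_{\bt}$ such that $\pi(e^{ig})$ is not central.}

Let $G$ be the additive group $C([0,\infty),\er)$, let $u(g)=\pi(e^{ig})$, and let $\mc L$ consist of the groups $S_{\bt}$. Condition (i) is Lemma \ref{lem:strat}, and (ii) is our assumption.

For (iii), let $g_n+S_{\bt^n}$ be a decreasing sequence of cosets, so that $g_m-g_n\in S_{\bt^n}$ for $n\leq m$. Choose $0=r_0<r_1<\cdots$ tending to infinity such that, whenever $n\leq m$ and $m\geq1$,
\begin{itemize}
\item $g_m-g_n$ has oscillation at most $1/m$ on each interval of $\bt^n$ that meets $[r_m,\infty)$, and
\item $(r_m,r_{m+1})$ contains a point of $\bt^n$.
\end{itemize}
Let $g$ be a continuous function such that $g-g_m$ is constant on $[r_m,r_{m+1}]$ for each $m$. Fix $n$. An interval of $\bt^n$ that is far enough out lies in $[r_m,r_{m+2}]$ for some large $m$, and on it $g-g_n$ has oscillation at most $2/m$. Thus $g\in g_n+S_{\bt^n}$ for every $n$.

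\subsection*{Second case} \emph{There is a partition $\bt$ such that $\pi(e^{ig})$ is central for all $g\in S_{\bt}$.}

Differentiating $s\mapsto e^{isg}$, we see that $\pi(g)$ is central for every bounded $g\in S_{\bt}$. Let $\theta$ be an increasing homeomorphism of $[0,\infty)$ with $\theta(t_n)=\sqrt n$. Put $k_m=(1-|\theta-m|)_+$ for $m\geq0$. These functions form a partition of unity. For every bounded real sequence $(\lambda_m)$, the sum $\sum\lambda_mk_m$ is a Lipschitz function of $\theta$, so it belongs to $S_{\bt}$ and is central modulo $A$. For $m\geq1$ put
\[J_m=\theta^{-1}((m-1,m+1)),\qquad p_m=p_{J_m},\qquad g_m=k_{m-1}+k_m+k_{m+1}.\]
Then $g_m=1$ on $J_m$, and $g_m$ vanishes outside $\theta^{-1}((m-2,m+2))$.

Fix for the moment $r\in\{0,1,2,3\}$, and let $m$ range over the positive integers congruent to $r$ modulo $4$. Then the functions $g_m$ are pairwise orthogonal. Let $\mc D_r\subseteq M(A)$ be the C*-algebra of all sums $x=\sum_mx_m$, where $x_m\in A_{J_m}$ is a bounded sequence. The next lemma says that, as far as $\mc D_r$ can tell, every multiplier is block diagonal.

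\begin{Lemma}\label{lem:block}
Let $x=\sum_mx_m\in\mc D_r$ and $b\in M(A)$. Then $xb-\sum_mx_mbg_m\in A$, and
\begin{equation}\label{eq:comm}
\norm{\pi([x,b])}=\limsup_m\norm{g_m[x_m,b]g_m}.
\end{equation}
\end{Lemma}
\begin{proof}
For a sequence of signs $\lambda=(\lambda_m)$ let $g_\lambda=\sum_m\lambda_mg_m$ and $p_{\lambda,N}=\sum_{m\geq N}\lambda_mp_m$. Integrating in the weak operator topology over independent uniform signs gives
\[\int p_{\lambda,N}[g_\lambda,b]\,d\lambda=\sum_{m\geq N}p_mb(1-g_m).\]
For each $\lambda$ we have $[g_\lambda,b]\in A$, so $\norm{p_{\lambda,N}[g_\lambda,b]}\to0$ as $N\to\infty$. These norms are lower semicontinuous in $\lambda$ and bounded by $2\norm b$. By dominated convergence, the right-hand side tends to $0$ in norm.

Multiplying on the left by $x$, we find that $\sum_mx_mb(1-g_m)$ converges in norm, and hence lies in $A$. This is the first assertion. Applying it to $x^*$ and $b^*$, we also get $bx-\sum_mg_mbx_m\in A$. Since $x_mbg_m-g_mbx_m=g_m[x_m,b]g_m$, equation \eqref{eq:comm} follows from Fact \ref{fact:basic}\ref{f:sum}.
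\end{proof}

Let $G_r$ be the group of unitaries in $1+\mc D_r$, and let $u$ be the restriction of $\pi$ to $G_r$. For $w=1+\sum x_m\in G_r$ write $w(m)=1+x_m$. Multiplication in $G_r$ is coordinatewise, and every sequence of unitaries $w(m)\in1+A_{J_m}$ defines an element of $G_r$. Let $\mc L_r$ consist of the groups
\[L_r(B)=\{w\in G_r:[w,b]\in A\text{ for all }b\in B\},\qquad B\subseteq M(A)\text{ countable}.\]
Condition (i) is immediate.

For (iii), let $w_nL_r(B_n)$ be a decreasing sequence of cosets. If $j\leq n$ and $b\in B_j$, then by \eqref{eq:comm}
\[\epsilon(j,b,n,m):=\norm{g_m[w_j(m)^*w_n(m),b]g_m}\longrightarrow0\qquad(m\to\infty).\]
Enumerate the pairs $(j,b)$ with $b\in B_j$. Choose $N_1<N_2<\cdots$ so that $\epsilon(j,b,n,m)\leq1/n$ whenever $m\geq N_n$, $j\leq n$, and $(j,b)$ is among the first $n$ pairs. Define $w\in G_r$ by $w(m)=w_n(m)$ for $N_n\leq m<N_{n+1}$, and $w(m)=1$ for $m<N_1$. By \eqref{eq:comm} again, $w_j^*w\in L_r(B_j)$ for every $j$.

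It remains to show that (ii) holds for at least one value of $r$. Suppose not. Then there is a countable self-adjoint set $B\subseteq M(A)$ such that $\pi[L_r(B)]$ is central for all four values of $r$. By Theorem \ref{thm:comm} there is a self-adjoint $b\in M(A)$ such that $\pi(b)$ commutes with $\pi[B]$ and is not central.

Let $k^{(r)}$ be the sum of the $k_m$ with $m\geq1$ and $m\equiv r$. The four elements $\pi(k^{(r)})$ are central and add up to $1$. So for some $r$ the element $y=\pi(k^{(r)}b)$ is not central, and it commutes with $\pi[B]$. Put $v=(k^{(r)})^{1/2}=\sum_mk_m^{1/2}\in\mc D_r$. As $\pi(v)$ is central, Lemma \ref{lem:block} gives
\[y=\pi(vbv)=\pi(x),\qquad\text{where }x=\sum_mk_m^{1/2}bk_m^{1/2}\in\mc D_r.\]
Then $e^{isx}\in L_r(B)$ for all real $s$. Hence every $e^{isy}$ is central, and so is $y$. This contradiction proves (ii) for some $r$.

In both cases Lemma \ref{lem:tree} applies, so (1) implies (2). The proof of Theorem \ref{thmA} is complete. \qed

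\section{Azumaya coronas}\label{sec:Azumaya}

In this section $A$ is separable. We show that if $Q(A)$ is Azumaya then $A$ itself is a bundle of matrix algebras near infinity. Some care is needed, because $A$ need not have a large ideal of this form. For example, the algebra of sequences in $M_2$ converging to a multiple of $e_{11}$ has corona $\ell_\infty/c_0$.

\begin{Lemma}\label{lem:far}
Suppose that $Q(A)$ is Azumaya. Then there is $r$ such that
\begin{enumerate}[(1)]
\item $A_{(r,\infty)}$ is subhomogeneous, and
\item for every $t>r$ there is $t'$ with $p_{(r,t)}Ap_{(t',\infty)}=\{0\}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Both properties persist when $r$ is increased, so we may treat them separately.

Let $Q(A)$ be $n$-subhomogeneous, and suppose that no $A_{(r,\infty)}$ is. By Fact \ref{fact:basic}\ref{f:oz} there are disjoint bounded intervals $J_k$ tending to infinity and order zero maps $M_{n+1}\to A_{J_k}$ of norm one. Their sum induces a nonzero order zero map $M_{n+1}\to Q(A)$. Its image generates a subalgebra with an irreducible representation of dimension $n+1$, which is impossible. This proves (1).

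Apply Lemma \ref{lem:strat} to lifts of finitely many generators of $Q(A)$ over its center. We get a partition $\bt$ such that $\pi(g)$ is central for every bounded $g\in S_{\bt}$. Suppose that (2) fails for every $r$. Then we can recursively choose bounded intervals $J_1<J_1'<J_2<J_2'<\cdots$ and elements $y_k=p_{J_k}y_kp_{J_k'}$ of $A$ of norm one, in such a way that the number of points of $\bt$ between consecutive intervals tends to infinity. There is a bounded $g\in S_{\bt}$ that equals $1$ on each $J_k$ and $0$ on each $J'_k$. For $y=\sum y_k$ we get $[g,y]=y\notin A$, a contradiction.
\end{proof}

\subsection*{Proof of Theorem \ref{thmB}}
Fix $r$ as in Lemma \ref{lem:far}, and let $D=A_{(r,\infty)}$. For $s>r$ let $B_s$ be the quotient of $D$ by the ideal generated by $A_{(r,s)}$. The functional calculus of $h$ induces a nondegenerate homomorphism $C_0([s,\infty))\to B_s$, and we keep writing $h$ for the corresponding operator. Fact \ref{fact:basic} applies to $B_s$ with this $h$.

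\begin{Lemma}\label{lem:samecorona}
$Q(B_s)\cong Q(A)$ for every $s>r$.
\end{Lemma}
\begin{proof}
The quotient map extends to a surjection $q\colon M(D)\to M(B_s)$ \cite[Proposition 3.12.10]{Ped}. Let $\chi$ be a continuous function with values in $[0,1]$, equal to $0$ on $[0,r]$ and to $1$ on $[s,\infty)$. For $x\in M(A)$ we have $\chi x\chi\in M(D)$, and we put $\Theta(x)=q(\chi x\chi)$. Then $\Theta[A]\subseteq B_s$ and
\[\Theta(x)\Theta(y)-\Theta(xy)=q(\chi x(\chi^2-1)y\chi)\in B_s.\]
So $\Theta$ induces a $^*$-homomorphism $Q(A)\to Q(B_s)$.

By Lemma \ref{lem:far}(2) there is $s'>s$ such that $A_{(s',\infty)}$ is orthogonal to the kernel of $D\to B_s$. Thus $q$ is isometric on $A_{(s',\infty)}$. It follows that $\norm{kxk}=\norm{k\Theta(x)k}$ for every bounded continuous $k$ vanishing on $[0,s']$; this is immediate for compactly supported $k$, and passes to the limit. By Fact \ref{fact:basic}\ref{f:norm} the induced map is isometric.

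Finally, let $k$ vanish on $[0,s']$ and equal $1$ near infinity. Since $kA\subseteq\overline{DA}$, we have $kyk\in M(A)$ for every $y\in M(D)$. Also $\Theta(kyk)-q(y)\in B_s$. So the induced map is onto.
\end{proof}

Every irreducible representation $\sigma$ of $B_s$ is finite dimensional, and $\sigma(h)$ is a matrix with eigenvalues in $[s,\infty)$. We use the following two observations.

\begin{enumerate}[(A)]
\item\label{obsA} For every $t$ there is $t'$ such that, if $\sigma(h)$ has an eigenvalue below $t$, then all its eigenvalues are at most $t'$.
\item\label{obsB} Let $\sigma_k\colon B_s\to M_n$ be irreducible, and suppose that the least eigenvalue of $\sigma_k(h)$ tends to infinity. After passing to a subsequence, the limit of the maps $\sigma_k\colon M(B_s)\to M_n$ along any nonprincipal ultrafilter induces an irreducible representation of $Q(B_s)$.
\end{enumerate}
Observation \ref{obsA} follows from Lemma \ref{lem:far}(2) and irreducibility. For \ref{obsB}, arrange that the spectra of the $\sigma_k(h)$ lie in disjoint bounded open intervals $J_k$. The limit vanishes on $B_s$. Given $Y\in M_n$, choose a bounded sequence $y_k\in(B_s)_{J_k}$ with $\sigma_k(y_k)=Y$. Then $\sigma_k(\sum_jy_j)=Y$ for all $k$, so the limit is onto $M_n$.

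Let $F\subseteq M(B_{r+1})$ be a finite set whose image generates $Q(B_{r+1})$ over its center. There are $s\geq r+1$ and $\delta>0$ with the following property: for every irreducible representation $\sigma$ of $B_s$ and every nontrivial projection $T$,
\begin{equation}\label{eq:irr}
\max_{b\in F}\norm{[T,\sigma(b)]}>\delta.
\end{equation}
Otherwise \ref{obsB}, applied in $B_{r+1}$, would give an irreducible representation of $Q(B_{r+1})$ in which a nontrivial projection commutes with the image of $F$. That is impossible, since the center acts by scalars.

Put $B=B_s$ for this $s$. Suppose that irreducible representations $\sigma_\lambda\colon B\to M_n$ converge pointwise to $\sigma\neq0$. Then $\sigma(e)\neq0$ for some compactly supported function $e$ of $h$. By \ref{obsA}, there is another such function $e'$ with $\sigma_\lambda(e')=1$ for all large $\lambda$. Hence $\sigma(e')=1$, and $\sigma_\lambda(b)=\sigma_\lambda(be')\to\sigma(b)$ for all $b\in M(B)$. By \eqref{eq:irr}, $\sigma$ is irreducible. Lemma \ref{lem:split} now shows that $B$ is a finite direct sum of homogeneous algebras. Its spectrum $X$ is locally compact, Hausdorff and second countable. It is not compact, since $Q(B)\neq0$.

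We next identify the center. The algebra $C(X^*)=C_b(X)/C_0(X)$ embeds into $Z(Q(B))$. For $y\in M(B)$ let $\tr(y)\in C_b(X)$ be its fiberwise normalized trace. Suppose that $y-\tr(y)\notin B$. By Fact \ref{fact:basic}\ref{f:norm} and \ref{obsA}, there is a sequence $\sigma_k$ as in \ref{obsB} along which $\norm{\sigma_k(y-\tr(y))}$ is bounded away from $0$. In the resulting irreducible representation $y$ is not scalar, so $y$ is not central modulo $B$. Therefore $Z(Q(B))=C(X^*)$.

It remains to count. Write $Q=Q(A)$ and $Z=Z(Q)$; both have cardinality $\cc$. An automorphism of $Q$ that fixes $Z$ pointwise is determined by its values on finitely many generators. So the restriction map $\Aut(Q)\to\Aut(Z)$ has kernel of size at most $\cc$.

For $\alpha\in\Aut(Z)$ let $Q^\alpha$ denote $Q$ with the $Z$-module structure $z\cdot x=\alpha(z)x$. If $Q^\alpha\cong Q^\beta$ as $^*$-algebras over $Z$, then $\beta\alpha^{-1}$ extends to an automorphism of $Q$. Each $Q^\alpha$ is a finitely generated projective $Z$-module. It is therefore described, with its product and involution, by finitely many elements of $Z$. So there are at most $\cc$ isomorphism classes, and the image of $\Aut(Q)$ has index at most $\cc$ in $\Aut(Z)$. This gives $\cc\cdot|\Aut(Q)|=\cc\cdot|\Aut(Z)|$. \qed

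\subsection*{Proof of Corollary \ref{corC}}
By Theorem \ref{thmA} we may assume that $Q(A)$ is Azumaya. Take $r$ as in Lemma \ref{lem:far}. Let $e\in C_0([0,\infty))$ have values in $[0,1]$ and equal $1$ exactly on $[0,r]$. Then $\overline{(1-e)A(1-e)}=A_{(r,\infty)}$ is subhomogeneous, so case (2) does not occur.

In case (1), $A$ has an increasing sequence of projections as an approximate unit, so we may choose $h$ with spectrum in $\en$. Then the algebra $B$ of Theorem \ref{thmB} also has an approximate unit of projections. Their supports are compact open sets covering $X$. Hence $X$ is the disjoint union of infinitely many nonempty compact open sets $X_n$, and
\[C(X^*)=\prod_nC(X_n)\Big/\bigoplus_nC(X_n).\]
This algebra is countably saturated \cite[Theorem 1.5]{FS}, so under CH it has $2^{\cc}$ automorphisms \cite[Theorem 3.1]{FS}. Apply Theorem \ref{thmB}. \qed

\section{Failure of quantifier-free saturation}\label{sec:sat}

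We now prove Theorem \ref{thmD}. The idea is to arrange finite dimensional blocks along infinitely many rays. The type will ask for an element that vanishes at the start of almost every ray but has norm one at the far end of each ray. Property (T) will prevent the passage from $0$ to $1$.

\subsection*{An inequality from property (T)}
The group $\Gamma=\zet^3\rtimes\mathrm{SL}_3(\zet)$ has property (T) \cite[\S\S1.4 and 1.7]{BHV}. So there are a finite $S\subseteq\Gamma$ and $\kappa>0$ such that, in every unitary representation of $\Gamma$,
\begin{equation}\label{eq:T}
\kappa^2\operatorname{dist}(\xi,\text{invariant vectors})^2\leq\sum_{g\in S}\norm{g\xi-\xi}^2 .
\end{equation}

Throughout this section $m$ ranges over the positive even integers and $j$ over the positive odd ones. The sets $R_j=\{2j,4j,8j,\ldots\}$ are the rays. Let $O_m$ be the set of characters of $\zet^3$ of order exactly $m$. Let $\rho_m$ be the representation of $\Gamma$ on $\ell^2(O_m)$ in which $\zet^3$ acts diagonally by these characters and $\mathrm{SL}_3(\zet)$ permutes them. The permutation action is transitive, so the $\rho_m$ are irreducible. They are pairwise inequivalent, as one sees by restricting to $\zet^3$. Their dimensions $d_m=m^3\prod_{p\mid m}(1-p^{-3})$ satisfy $d_{2m}=8d_m$. Identify $\ell^2(O_m)$ with $\ce^{d_m}$, and let $\iota_{m,1},\ldots,\iota_{m,8}\colon\ce^{d_m}\to\ce^{d_{2m}}$ be the inclusions of the eight consecutive blocks of coordinates.

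Suppose we are given Hilbert spaces $K_m$ and contractions $t_m\colon K_m\to K_{2m}$. Put $H_m=\ce^{d_m}\otimes K_m$ and $H'=\bigoplus_mH_m$. Define operators on $H'$ by
\begin{equation}\label{eq:wv}
w_g|_{H_m}=\rho_m(g)\otimes1\quad(g\in S),\qquad v_k|_{H_m}=\iota_{m,k}\otimes t_m\quad(k\leq8).
\end{equation}
For an operator $y$, let $\EE_m(y)\in\mc B(K_m)$ be obtained by compressing $y$ to $H_m$ and taking the normalized trace over $\ce^{d_m}$.

\begin{Lemma}\label{lem:key}
Let $x\in\mc B(H')$ be a positive contraction, and put
\[a=\kappa^{-2}\sum_{g\in S}[w_g,x]^*[w_g,x]+\Big|x-\sum_kv_kx^2v_k^*\Big|.\]
Write $x_m=\EE_m(x)$ and $a_m=\EE_m(a)$. Then for all $j$ and $m$,
\[x_{2j}\leq a_{2j}\qquad\text{and}\qquad x_{2m}\leq t_m(x_m^2+a_m)t_m^*+a_{2m}.\]
\end{Lemma}
\begin{proof}
Give the space of linear maps $T\colon\ce^{d_m}\to H'$ the normalized Hilbert--Schmidt norm. The group $\Gamma$ acts unitarily on it, with $g\cdot T=w_gT\rho_m(g)^{-1}$ for $g\in S$. By Schur's lemma the invariant vectors are the maps $V_\eta\colon\zeta\mapsto\zeta\otimes\eta$, for $\eta\in K_m$. For every $y$ we have $\langle yV_\eta,V_{\eta'}\rangle=\langle\EE_m(y)\eta,\eta'\rangle$. So the projection of $xV_\eta$ onto the invariant vectors is $V_{x_m\eta}$. Also
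\[g\cdot(xV_\eta)-xV_\eta=[w_g,x]V_\eta\,\rho_m(g)^{-1}.\]
Applying \eqref{eq:T} to $xV_\eta$, we obtain
\[\EE_m(x^2)\leq x_m^2+a_m.\]
Now $x\leq\sum_kv_kx^2v_k^*+a$. The map $\EE_{2j}$ sends $\sum_kv_kx^2v_k^*$ to $0$, and $\EE_{2m}$ sends it to $t_m\EE_m(x^2)t_m^*$. The two inequalities follow.
\end{proof}

Suppose in addition that we have positive operators $c_m\in\mc B(K_m)$ of norm one with
\begin{equation}\label{eq:ct}
t_mc_m=t_m,\qquad t_mt_m^*=c_{2m}.
\end{equation}
Let $\hat c_m$ be $1\otimes c_m$ on $H_m$ and $0$ elsewhere, and let $c^j=\sum_{m\in R_j}\hat c_m$. In each of the two cases below, the operators $w_g$, $v_k$ and $c^j$ will belong to an algebra, and each $\hat c_m$ to a given ideal of it. Over the quotient we consider the type $\mathbf p(x)$ consisting of
\begin{gather*}
0\leq x\leq1,\qquad [w_g,x]=0\quad(g\in S),\\
x=\sum_kv_kx^2v_k^*,\qquad c^j\leq x\quad(j\text{ odd}).
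\end{gather*}
This is a countable quantifier-free type, since for self-adjoint $z\leq1$ the relation $z\geq0$ says that $\norm{1-z}\leq1$.

Each finite part of $\mathbf p$ is realized. Indeed, the positive contraction $x=\sum_{j\leq n}c^j$ commutes with the $w_g$, and by \eqref{eq:ct}
\[x-\sum_kv_kx^2v_k^*=\sum_{j\leq n}\hat c_{2j},\]
which lies in the ideal. It remains, in each case, to produce the operators and to show that $\mathbf p$ is not realized.

\subsection*{Proof of Theorem \ref{thmD}(1)}
Let $\sigma$ be an irreducible representation of $A$ with non-unital image. Then $\sigma(h)$ is unbounded. So there are disjoint bounded open intervals $J_2<J_4<\cdots$ tending to infinity such that $\sigma(p_{J_m})$ has rank at least $d_m$. By Fact \ref{fact:basic}\ref{f:oz}, choose contractive order zero maps $\phi_m\colon M_{d_m}\to A_{J_m}$ and unit vectors $\xi_m$ with $\sigma(\phi_m(e_{11}))\xi_m=\xi_m$. On $[0,1]$ consider the continuous functions
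\[f(t)=\min(1,2t),\qquad f_0(t)=(2t-1)_+,\qquad l(t)=\sqrt{f(t)/t},\]
where $l(0)=\sqrt2$. Note that $ff_0=f_0$. Using the functional calculus for order zero maps \cite{WZ}, put $\psi_m=f(\phi_m)$ and $r_m=f_0(\phi_m(e_{11}))$. Then $\psi_m(e_{11})r_m=r_m$ and $\sigma(r_m)\xi_m=\xi_m$.

We define, by recursion along each ray, positive contractions $z_m\in\overline{r_mAr_m}$ with $\sigma(z_m)\xi_m=\xi_m$. Start with $z_{2j}=r_{2j}$. Given $z_m$, use Kadison's transitivity theorem to choose a contraction $u_m\in A$ with $\sigma(u_m)\xi_m=\xi_{2m}$, and put
\[s_m=r_{2m}u_mf_0(z_m),\qquad z_{2m}=s_ms_m^*.\]
The contraction $\sigma(s_m)$ sends $\xi_m$ to $\xi_{2m}$, so its adjoint sends $\xi_{2m}$ to $\xi_m$. Hence $z_{2m}$ is as required. Now let
\[c_m=f(z_m),\qquad t_m=l(z_{2m})s_m .\]
These elements of $A$ satisfy \eqref{eq:ct}. Moreover $\norm{c_m}=1$ and $\psi_m(e_{11})c_m=c_m$.

Let $K_m=\overline{c_mH}$. Since $\psi_m(e_{11})$ is the identity on $K_m$, the map $e_i\otimes\eta\mapsto\psi_m(e_{i1})\eta$ identifies $\ce^{d_m}\otimes K_m$ with a subspace $H_m$ of $p_{J_m}H$. This subspace reduces $\psi_m$, and $\psi_m(z)$ acts on it as $z\otimes1$. The element $t_m$ maps $K_m$ into $K_{2m}$ and vanishes on $K_m^\perp$. Put
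\begin{align*}
w_g&=\sum_m\psi_m(\rho_m(g)),\\
v_k&=\sum_m\sum_{i\leq d_m}\psi_{2m}(e_{(k-1)d_m+i,\,1})\,t_m\,\psi_m(e_{1i}),\\
\hat c_m&=\sum_{i\leq d_m}\psi_m(e_{i1})\,c_m\,\psi_m(e_{1i}).
\end{align*}
Then $\hat c_m\in A$, and $w_g,v_k,c^j\in M(A)$ by Fact \ref{fact:basic}\ref{f:sum}. The space $H'=\bigoplus H_m$ reduces all these operators, and on it they are the operators described above. The $v_k$ and the $\hat c_m$ vanish on the orthogonal complement of $H'$. So $\mathbf p$ is a finitely satisfiable type over $Q(A)$.

Suppose that $\mathbf p$ is realized, and lift a realization to a positive contraction $x'\in M(A)$. Then $x=\sum_kv_k(x')^2v_k^*$ is another such lift, and it is supported on $H'$. The operator $a$ of Lemma \ref{lem:key} belongs to $A$. Hence
\[\norm{a_m}\leq\norm{p_{J_m}ap_{J_m}}\to0.\]
Fix $j$ so large that $\norm{a_m}\leq1/8$ for all $m\in R_j$. By Lemma \ref{lem:key},
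\[\norm{x_{2j}}\leq1/8\qquad\text{and}\qquad\norm{x_{2m}}\leq\norm{x_m}^2+1/4\quad(m\in R_j).\]
By induction, $\norm{x_m}\leq1/2$ for all $m\in R_j$. On the other hand $c^j\leq x+a'$ for some positive $a'\in A$. For $m\in R_j$ this gives $c_m\leq x_m+\EE_m(a')$, so $1\leq\norm{x_m}+\norm{\EE_m(a')}$. The last term tends to $0$, a contradiction. \qed

\subsection*{Proof of Theorem \ref{thmD}(2)}
Let $\tau$ be the tracial state of $N$. Identify $\ell^2$ with $\bigoplus_m\ce^{d_m}$, and take $K_m=L^2(N,\tau)$ and $t_m=c_m=1$. The operators $w_g$, $v_k$ and $c^j$ belong to $M=N\,\overline\otimes\,\mc B(\ell^2)$, each $\hat c_m$ belongs to $\mc K$, and $\EE_m$ maps $M$ into $N$. Thus $\mathbf p$ is a finitely satisfiable type over $M/\mc K$.

Suppose that a positive contraction $x\in M$ lifts a realization. The operator $a$ of Lemma \ref{lem:key} lies in $\mc K$. So $a\leq1/16+y$ for some positive $y\in M$ of finite trace. The elements $y_m=\EE_m(y)$ satisfy $\sum_m\tau(y_m)<\infty$, and Lemma \ref{lem:key} gives
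\[x_{2j}\leq1/16+y_{2j},\qquad x_{2m}\leq x_m^2+1/8+y_m+y_{2m}.\]

For positive $b\in N$ let $\lambda_s(b)$ be the trace of its spectral projection for $(s,\infty)$. This quantity is monotone in $b$, it is at most $\tau(b)/s$, and $\lambda_{s+t}(b+b')\leq\lambda_s(b)+\lambda_t(b')$; see \cite{FK}. Since $\lambda_{1/4}(x_m^2)=\lambda_{1/2}(x_m)$, the numbers $\mu_m=\lambda_{1/2}(x_m)$ satisfy
\[\mu_{2j}\leq8\tau(y_{2j}),\qquad\mu_{2m}\leq\mu_m+8\tau(y_m)+8\tau(y_{2m}).\]
Fix $j$ with $\sum_{m\in R_j}\tau(y_m)\leq1/32$. Then for all $m\in R_j$ we have $\mu_m\leq1/2$, and so $\tau(x_m)\leq3/4$.

On the other hand $c^j\leq x+a'$ for some positive $a'\in\mc K$. Hence $1\leq\tau(x_m)+\tau(\EE_m(a'))$ for $m\in R_j$. Since $a'$ is a norm limit of elements of finite trace, the last term tends to $0$. This is a contradiction. \qed

\section{Conclusions and questions}

By Theorems \ref{thmA} and \ref{thmB}, the number of automorphisms of the corona of a separable algebra under CH is no longer a noncommutative question. What is left is the topological problem behind \cite[Conjecture 6.2]{FS}. Our methods say nothing about it, because a commutative algebra has no locally inner automorphism other than the identity.

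\begin{problem}
Characterize the locally compact, noncompact Polish spaces $X$ for which CH implies that $X^*$ has $2^{\cc}$ autohomeomorphisms.
\end{problem}

The proof of Theorem \ref{thmA} does not use countable degree-$1$ saturation. It uses the approximate unit directly, in order to produce unitaries at limit stages. It is natural to ask whether this can be avoided.

\begin{Question}
Assume CH. Does every simple, infinite dimensional, countably degree-$1$ saturated C*-algebra of cardinality $\cc$ have an outer automorphism?
\end{Question}

Theorem \ref{thmD} shows that if $A$ is $\sigma$-unital and $Q(A)$ is countably quantifier-free saturated, then every primitive quotient of $A$ is unital. This condition is not sufficient, as $C_0(\er^2)$ shows \cite{FV}. Farah and Vignati also asked about countable homogeneity, which fails for the Calkin algebra \cite{FHi}. That part of their question is not answered by our type.

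\begin{Question}
Can the corona of a simple, separable, non-unital C*-algebra be countably homogeneous?
\end{Question}

\end{document}
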